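\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notationconv}[theorem]{Notation/Convention}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathscr D}
\newcommand{\cF}{\mathscr F}
\newcommand{\cH}{\mathscr H}
\newcommand{\cJ}{\mathscr J}
\newcommand{\cK}{\mathscr K}
\newcommand{\cO}{\mathscr O}
\newcommand{\cP}{\mathscr P}
\newcommand{\cX}{\mathscr X}
\newcommand{\cY}{\mathscr Y}
\newcommand{\cZ}{\mathscr Z}
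\newcommand{\gM}{\mathfrak M}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\gquot}{/\!\!/}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Moduli of Calabi--Yau hypersurfaces]{GIT versus Baily--Borel compactification for Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Laza and O'Grady predicted, and Ascher, DeVleming and Liu proved, that the Baily--Borel and GIT compactifications of the moduli space of quartic $K3$ surfaces are joined by the ample models of the divisors $\lambda+\beta\Delta$. We show that this structure exists for Calabi--Yau hypersurfaces of every dimension, where the moduli space is no longer locally symmetric. The Calabi--Yau limits which are not hypersurfaces form the support of a $\QQ$-Cartier divisor $\Delta$. The sections of the classes $k\lambda+l\Delta$ which are holomorphic at the boundary form a finitely generated ring. As $\beta$ grows, finitely many birational contractions lead from a modification of the Baily--Borel boundary to the GIT quotient, and their centers in the moduli space are determined by log canonical thresholds. For quintic threefolds we prove a Koecher principle: the condition at the boundary is automatic, and the first modification is small.
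\end{abstract}

\maketitle

\section{Introduction}
A moduli space of polarized varieties with trivial canonical class can be compactified by invariant theory or by Hodge theory, and one would like to know how to pass from one compactification to the other. For $K3$ surfaces of low degree this problem goes back to Shah~\cite{shah} and Looijenga~\cite{looijenga}. Laza and O'Grady~\cite{lo19,lo18} proposed to interpolate by means of the section rings of $\lambda+\beta\Delta$, where $\lambda$ is the Hodge class and $\Delta$ is supported on the locus of $K3$ surfaces that are missed by GIT. Their \emph{Hassett--Keel--Looijenga program} asserts that these rings are finitely generated, and that they decompose the inverse of the period map into a small modification of the Baily--Borel boundary followed by finitely many flips and contractions. They carried it out for double covers of a quadric~\cite{lo21}. The case of quartic surfaces was settled by Ascher, DeVleming and Liu~\cite{adl23}; see also Hattori--Maeda~\cite{hm} for rational elliptic surfaces. In each of these cases the moduli space is locally symmetric, and the semistable objects have been classified.

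Bakker, Filipazzi, Mauri and Tsimerman~\cite{bfmt} have recently constructed a Baily--Borel compactification for every moduli space of polarized Calabi--Yau varieties. The program therefore makes sense for quintic threefolds and their higher dimensional analogues, and the indeterminacy of the resulting period map has been studied by Park~\cite{park25,park26}. However, there is no longer a hyperplane arrangement to guide us, and a classification is impractical: the strictly semistable quintics alone fall into $21$ families~\cite{shibata}. It is not even clear at the outset that the varieties missed by GIT form a divisor. The purpose of this paper is to establish the program for Calabi--Yau hypersurfaces of every dimension.

Let us describe the results. Fix $n\ge 4$, let $P:=\PP^{n-1}$, and let
\[
\gM:=|\cO_P(n)|\gquot\SL(n).
\]
Let $\cF$ be the normalization of the irreducible component containing the smooth hypersurfaces in the coarse moduli space of polarized Calabi--Yau varieties with canonical singularities. Let $\cF^*$ be its Baily--Borel compactification with respect to the Hodge class $\lambda$, and let $\cF^\circ\subset\cF$ be the open subset parametrizing hypersurfaces. For $n=4$ the complement of $\cF^\circ$ is the union of the hyperelliptic and unigonal divisors.

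A one-parameter family of hypersurfaces has, after base change, a log canonical limit $(Y,X)$, where $Y$ is a klt Fano degeneration of $P$ and $X$ is an anticanonical divisor. The hyperplane class specializes to a Weil divisor $L$ on $Y$ with $h^0(L)=n$. Our divisor $\Delta$ measures the vanishing of the Jacobian of a basis of sections of $L$. In other words, its class is
\begin{equation}\label{deltaclass}
\Delta=c_1\big(\pi_*\cO(K_\pi+nL)\big)-c_1\big(\pi_*\cO(L)\big),
\end{equation}
where $\pi$ is the family of ambient varieties. We say that a section of $k\lambda+l\Delta$ is \emph{holomorphic at the boundary} if it has no pole at any such limit, see Definition~\ref{dfn:holo}. For $l=0$ this is the growth condition that defines $\cF^*$. We let $R_{k,l}$ be the space of these sections, and we set
\[
\cF(\beta):=\Proj\bigoplus_{k\ge0}R_{k,\beta k},\qquad \beta\in\QQ_{\ge 0}.
\]

\begin{theorem}\label{thm:main}
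Let $n\ge4$. Then the following hold.
\begin{enumerate}
\item $\Delta$ is an effective $\QQ$-Cartier divisor on $\cF$, with support $\cF\setminus\cF^\circ$.
\item The ring $R:=\bigoplus_{k,l\ge0}R_{k,l}$ is finitely generated, and all the $\cF(\beta)$ are GIT quotients of one blow-up of $|\cO_P(n)|$. There are rational critical values
\[
0=\beta_0<\beta_1<\dots<\beta_s\le \tfrac n2-1
\]
between which $\cF(\beta)$ is constant.
\item $\cF(0)=\cF^*$, and $\cF(\beta)=\gM$ for $\beta\ge\frac n2-1$. The model $\wh\cF:=\cF(\beta)$, for $0<\beta<\beta_1$, maps to $\cF^*$, and the map is an isomorphism over $\cF$.
\item For $i\ge1$ there are birational morphisms
\[
\cF(\beta_i-\epsilon)\longrightarrow\cF(\beta_i)\longleftarrow\cF(\beta_i+\epsilon),
\]
which are isomorphisms over $\cF^\circ$. The divisor $-\Delta$ is relatively ample for the first one. The second one is small, and $\Delta$ is relatively ample for it.
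\item Every point of $\cF$ is represented by the divisor $X$ of a plt limit $(Y,X)$. The point lies outside the stable base locus of $\bigoplus_kR_{k,\beta k}$ if and only if the pair
\begin{equation}\label{lcpair}
\Big(Y,\ \tfrac{1}{1+\beta}X+\tfrac{\beta}{1+\beta}(H_1+\dots+H_n)\Big)
\end{equation}
is log canonical for all linearly independent $H_1,\dots,H_n\in|L|$.
\end{enumerate}
\end{theorem}

For $K3$ surfaces no condition at the boundary is needed, by the Koecher principle. Our second result says that the same is true for quintic threefolds.

\begin{theorem}\label{thm:quintic}
Let $n\le5$. Then $R_{k,l}=H^0(\cF,k\lambda+l\Delta)$ for all $k,l\ge0$. In particular the full section rings $R(\cF,\lambda+\beta\Delta)$ are finitely generated. The complement of $\cF$ in $\wh\cF$ has codimension at least $2$, and $\wh\cF\to\cF^*$ is the small modification on which the closure of $\Delta$ is $\QQ$-Cartier and relatively ample.
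\end{theorem}

For $n=4$ more precise results are contained in~\cite{adl23}. To our knowledge both theorems are new for $n\ge5$. The K-moduli spaces of the pairs $(P,cX)$ give another chain of models of $\gM$ in every dimension~\cite{adl24}; their limit as $c\to1$ is the subject of~\cite{abb}. In order to identify these with models of $\lambda+\beta\Delta$ one must know, among other things, that no wall creates a new divisor as $c$ decreases. This is known for quartics, and we do not know it for $n\ge5$. We use K-moduli only as a source of limits $(Y,X)$. Our stability condition is~\eqref{lcpair}, a variant of the condition on basis type divisors of Fujita--Odaka~\cite{fo}. Its advantage is that $H_1+\dots+H_n$ belongs to the same linear system as $X$. Thus, if~\eqref{lcpair} is log canonical, then so is $(Y,X')$ for a general $X'\in|-K_Y|$. This is what prevents new divisors from appearing.

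In Section~\ref{sec:val} we describe $R$ by inequalities on valuations, and we identify the two ends of the chain. Finite generation is proved in Section~\ref{sec:fg}, by applying the b-semiampleness theorem of~\cite{bfmt} to \emph{two} hypersurfaces with weights $c$ and $1-c$. In Section~\ref{sec:delta} we construct $\Delta$. The difficulty is that~\eqref{deltaclass} involves $Y$, while $\cF$ remembers only $X$; it is overcome by a decomposition of the diagonal. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:flips}, and Theorem~\ref{thm:quintic} is proved in Section~\ref{sec:koecher}.

We should also say what is not proved. We do not list the critical values for $n\ge5$, and we do not know whether the centers of the modifications are Hodge loci, as they are for quartics. We treat only the divisor~\eqref{deltaclass}, and not arbitrary divisors with the same support. Lastly, we do not know whether the Koecher principle holds for $n\ge6$.

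\begin{notationconv}
We work over $\CC$, and we follow~\cite{kollar} for singularities of pairs. We let $V$ be the space of forms of degree $n$ in $x_1,\dots,x_n$, and $N:=\dim V$. The ring of invariants is $\bigoplus_k I_k:=\CC[V]^{\SL(n)}$, and $X_f$ is the hypersurface defined by $f$. In the definition of $\cF$ the hypersurfaces are polarized by $\cO(r)$, where $r$ is so divisible that $rL$ is Cartier on every member of the bounded family $\cP$ of Subsection~\ref{subsec:family}. A section of a $\QQ$-line bundle is called regular if its sufficiently divisible powers are. We count isomorphisms among small morphisms.
\end{notationconv}

\section{Meromorphic forms and valuations}\label{sec:val}

\subsection{Invariants as sections of the Hodge bundle}
Let $\Omega:=\sum_i(-1)^ix_i\,dx_1\wedge\dots\wedge\wh{dx_i}\wedge\dots\wedge dx_n$. For $0\ne f\in V$ the quotient $\Omega/f$ is a rational form of top degree on $P$, and its residue spans $H^0(X_f,\omega_{X_f})$.

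Hypersurfaces with canonical singularities are GIT stable (a result of Tian, see~\cite{park25}). The remaining ones form a proper closed subset of the discriminant, hence they have codimension at least $2$ in $V$. The moduli space of the former maps quasi-finitely and birationally to $\cF$. By Zariski's Main Theorem the map is an open embedding, with image $\cF^\circ$. It follows that
\begin{equation}\label{invariants}
I_k\cong H^0(\cF^\circ,k\lambda),\qquad F\longmapsto F(f)\,\big(\Res\,\Omega/f\big)^{\otimes k}.
\end{equation}

\subsection{Degenerations}
A \emph{valued field} is a finitely generated extension $K$ of $\CC$ with a divisorial valuation $\ord\colon K^*\to\QQ$. We let $O$ be the valuation ring, $t$ a uniformizer and $\kappa$ the residue field. The \emph{Gauss extension} $K(z_1,\dots,z_j)$ is the valued field in which the order of a polynomial is the least order of its coefficients. Every extension of valued fields is finite over a Gauss extension.

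A \emph{degeneration} is a valued field $K$ together with a form $f\in V_K$ on which no nonzero homogeneous invariant vanishes. Thus $X_f$ is smooth and $\Spec K\to\gM$ is dominant. In particular a degeneration has a \emph{center} on every projective birational model of $\gM$.

Let $w$ be a divisorial valuation of $K(P)$ extending $\ord$. We let $a(w)\ge0$ be its log discrepancy for the pair $(P_O,P_\kappa)$. For a form $g$ of degree $d$ we let $w(g):=w(g/x_i^d)$, where $x_i$ does not vanish on the center of $w$. We set
\[
\nu_w(g):=w(g)-a(w),\qquad g\in V_K.
\]
Then $-\nu_w(g)$ is the order along $w$ of $\Omega/g$, viewed as a logarithmic relative canonical form. Up to a constant, it is the weight function of Musta\c t\u a and Nicaise~\cite{mn}. Since this order is intrinsic, $\nu_w$ is unchanged by a change of coordinates in $\SL(n,K)$. Likewise, for $F\in I_k$, the number $\ord F(f)-k\nu_w(f)$ is unchanged by any linear change of coordinates, and by rescaling $f$.

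The numbers $a(w)$ and $w(g)$ do not change if $w$ is extended to $K'(P)$ with $K'/K$ finite. By Abhyankar's Lemma we can arrange in this way that $w$ and $K'$ have the same value group. We let $\Val(K)$ be the set of valuations with this last property, over all finite extensions $K'$. When dealing with finitely many of them, we replace $K$ by $K'$ without comment.

Coordinates are \emph{adapted} to $w\in\Val(K)$ if $w(\sum c_ix_i)=\min\ord c_i$ for all $c_i\in K$. Equivalently, the center of $w$ lies in no hyperplane of $P_\kappa$. We let
\[
\delta(w):=-\max\nu_w(y_1\cdots y_n),
\]
where $y_1,\dots,y_n$ runs through the bases of determinant $1$ of the linear forms over $K$. This number is independent of the coordinates, since the forms $\Omega/(y_1\cdots y_n)$ are exactly the forms $\pm\bigwedge_{i<n}d\log(y_i/y_n)$ attached to arbitrary bases.

\begin{lemma}\label{lmm:adapted}
Every $w\in\Val(K)$ admits adapted coordinates. In any coordinates $\delta(w)\le a(w)$, and in adapted coordinates equality holds. In particular $\delta(w)\ge0$, with equality if and only if $w$ is defined by the special fiber of a model of $P_K$ isomorphic to $P_O$.
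\end{lemma}
\begin{proof}
A primitive linear form $y$ satisfies $w(y)\le a(w)$, because $P_\kappa+V(y)$ has simple normal crossings. Hence the linear forms with $w(y)\ge0$ form an $O$-lattice, and a basis of this lattice gives adapted coordinates. The inequality $\delta(w)\le a(w)$ follows by taking $y_i=x_i$. If the $x_i$ are adapted and $y=Mx$ with $\det M=1$, then $w(y_i)$ is the least order in the $i$-th row of $M$, so $\sum w(y_i)\le0$. Lastly, $a(w)=0$ only for the valuation defined by $P_\kappa$.
\end{proof}

\subsection{The ring $R$}
For $F\in I_k$ and $l\ge0$ we let
\begin{equation}\label{order}
e_l(F;f,w):=\ord F(f)-k\,\nu_w(f)+l\,\delta(w).
\end{equation}
\begin{definition}\label{dfn:ring}
$R_{k,l}$ is the space of $F\in I_k$ such that $e_l(F;f,w)\ge0$ for all degenerations $(K,f)$ and all $w\in\Val(K)$.
\end{definition}
From now on $R$ and $\cF(\beta)$ refer to this definition. That it agrees with the one in the introduction is proved in Proposition~\ref{prp:sections}. The ring $R$ is normal, because it is cut out of a normal ring by inequalities on valuations.

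We recall from~\cite[Theorem 1.7]{bfmt}, and the klt version of Corollary 1.8 of loc.~cit., that the sections of moderate growth of the multiples of $\lambda$ form a finitely generated ring, whose $\Proj$ is a normal projective compactification $\cF^*$ of $\cF$. Moderate growth means that the section extends over the Schmid extension of the Hodge bundle. Along a degeneration, after a finite extension, the latter is generated by $\Res\,\Omega/f$ when $f$ is scaled so that $\max_w\nu_w(f)=0$. Thus $R_{k,0}$ is the space of sections of moderate growth, and
\begin{equation}\label{bbend}
\cF(0)=\cF^*.
\end{equation}

\subsection{The GIT end}
\begin{proposition}\label{prp:gitend}
If $l\ge(\frac n2-1)k$, then $R_{k,l}=I_k$.
\end{proposition}
\begin{proof}
Given $f$ and $w$, choose adapted coordinates and scale $f$ to be primitive. Then $\ord F(f)\ge0$, so that $e_l(F;f,w)\ge k\big(\frac n2a(w)-w(f)\big)$. Let $D\subset P_\kappa$ be the reduction of $X_f$. By inversion of adjunction it suffices to show that $(P_\kappa,\frac2nD)$ is log canonical at the generic point of the center of $w$.

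Let $\cJ$ be the multiplier ideal of $(1-\epsilon)\frac2nD$, for small $\epsilon>0$. By Nadel vanishing $H^i(\cJ(j))=0$ for $i>0$ and $j\ge2-n$. Hence $\cJ$ is $1$-regular, and $\cJ(1)$ has a nonzero section. So the locus where $(P_\kappa,\frac2nD)$ is not log canonical lies in a hyperplane. The center of $w$ does not.
\end{proof}

\begin{example}
For even $n$ the bound is sharp. Let $q$ be a nondegenerate quadratic form and $f=q^{n/2}+t^{n/2}g$, with $g$ generic. The monomial valuation with $w(q)=w(t)=1$ has $\delta(w)=1$ and $\nu_w(f)=\frac n2-1$. Since $q^{n/2}$ is semistable, some invariant $F$ does not vanish on it, and then $e_l(F;f,w)=l-(\frac n2-1)k$.
\end{example}

\section{Finite generation}\label{sec:fg}
In this section we keep the coordinates fixed, and we construct a finitely generated ring whose ring of invariants is $R$.

\subsection{The canonical bundle formula for two hypersurfaces}
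We will use the following results.

\begin{theorem}\label{thm:cbf}
Let $(Z,\Theta)\to S$ be an lc-trivial fibration of projective varieties, with $\Theta$ effective. Let $S'$ be a smooth projective birational model of $S$, and suppose that $(Z,\Theta)$ has a simultaneous log resolution over the complement of a simple normal crossing divisor of $S'$.
\begin{enumerate}
\item \emph{(\cite{ambro}, \cite[\S8.3--8.4]{kollarcbf}, \cite{fg})} The moduli part on any higher model is the pull-back of the moduli part $M_{S'}$.
\item \emph{(\cite[Theorem 1.5]{bfmt})} $M_{S'}$ is semiample.
\end{enumerate}
\end{theorem}

For $c\in[0,1]\cap\QQ$ and forms $f,g\in V_K$ defining smooth hypersurfaces, let
\[
m_c(f):=\max_w\big(c\,w(f)-a(w)\big),\qquad m_c(f,g):=\max_w\big(c\,w(f)+(1-c)w(g)-a(w)\big).
\]
The maxima exist and are computed on a log resolution. They are unchanged by finite extensions and by Gauss extensions, hence by all extensions of valued fields.

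\begin{proposition}\label{prp:semiample}
\begin{enumerate}
\item There are rational numbers $0=c_0<\dots<c_p=1$ such that, for every degeneration, $c\mapsto m_c(f)$ is affine on each interval $[c_i,c_{i+1}]$.
\item Given $c$, there are $r>0$ and a $\GL(n)$-stable subspace $U_c\subset\CC[V]_{rc}$ such that, for every degeneration,
\[
\min_{F\in U_c}\ord F(f)=r\,m_c(f).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $S:=\PP(V)\times\PP(V)$, and let $\cX_1,\cX_2\subset P\times S$ be the two universal hypersurfaces. Then
\[
(P\times S,\ c\cX_1+(1-c)\cX_2)\longrightarrow S
\]
is an lc-trivial fibration, and its log canonical class is the pull-back of $K_S+\cO_S(c,1-c)$. The hypothesis of Theorem~\ref{thm:cbf} involves only the support of the boundary, so one model $\rho\colon S'\to S$ works for all $c$.

For a prime divisor $E$ over $S$, let $d_c(E):=m_c(f,g)$, where $f,g$ are the universal forms, scaled to be primitive for $\ord_E$. If $A_S(E)$ is the log discrepancy of $E$, then the log canonical threshold over the generic point of $E$ is $A_S(E)-d_c(E)$. Hence the moduli part on any model is the pull-back of $\cO_S(c,1-c)$ minus $\sum d_c(E)E$. Let $D_c$ be this last sum on $S'$. Theorem~\ref{thm:cbf} says that $d_c(E)=\ord_E(D_c)$ for all $E$, and that $\rho^*\cO_S(c,1-c)-D_c$ is semiample.

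The divisor $D_c$ is effective and supported on a fixed divisor. Each of its coefficients is the maximum of finitely many rational affine functions of $c$. Thus $D_c$ is affine on the intervals of a rational subdivision of $[0,1]$. Moreover, for fixed $c$, there is a space $U'$ of polynomials of bidegree $(rc,r-rc)$ on $V\times V$ whose base scheme on $S'$ is $rD_c$.

Suppose that the coefficients of $f,g\in V_K$ are algebraically independent. The restriction of $\ord$ to $\CC(S)$ is divisorial or trivial. In both cases it follows that $m_c(f,g)$ is affine on the above intervals, and that
\[
\min_{F\in U'}\ord F(f,g)=r\,m_c(f,g).
\]
Now let the coefficients of $g$ be the variables of a Gauss extension of $K$. By Bertini's Theorem, applied on a log resolution for $f$, we have $m_c(f,g)=m_c(f)$. This proves the proposition for forms $f$ with algebraically independent coefficients, with $U_c$ the span of the coefficients of the elements of $U'$, viewed as polynomials in $g$.

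For an arbitrary degeneration, apply this to $h\cdot f$, where the entries of $h\in\GL(n)$ are the variables of a Gauss extension. Since $m_c(h\cdot f)=m_c(f)$, it suffices to replace $U_c$ by the span of its $\GL(n)$-translates.
\end{proof}

\subsection{The models $\cF(\beta)$ as GIT quotients}
For $(k,l)\neq(0,0)$ let
\[
\wt R_{k,l}:=\{F\in\CC[V]_k\mid \ord F(f)\ge(k+l)\,m_{k/(k+l)}(f)\ \text{for all degenerations}\}.
\]
Explicitly, the condition is that $\ord F(f)-k\nu_w(f)+l\,a(w)\ge0$ for all $f$ and $w$.

\begin{theorem}\label{thm:fg}
The ring $\wt R=\bigoplus\wt R_{k,l}$ is finitely generated, and $R=\wt R^{\SL(n)}$. In particular $R$ is finitely generated.
\end{theorem}
\begin{proof}
Let $\wt S\to\PP(V)$ be an equivariant resolution of the linear systems $U_{c_0},\dots,U_{c_p}$. Let $M_i$ be the free part of $U_{c_i}$, divided by $r$. Write $(k,l)=\xi(c_i,1-c_i)+\eta(c_{i+1},1-c_{i+1})$ with $\xi,\eta\ge0$. By Proposition~\ref{prp:semiample},
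\[
\wt R_{k,l}=H^0\big(\wt S,\lfloor\xi M_i+\eta M_{i+1}\rfloor\big).
\]
The multigraded section ring of finitely many semiample $\QQ$-divisors is finitely generated (Zariski). Hence so is the part of $\wt R$ lying over each of the $p$ cones, and so is $\wt R$.

Since $\delta(w)\le a(w)$, we have $R\subset\wt R^{\SL(n)}$. Conversely, let $F\in\wt R_{k,l}$ be invariant. We may compute $e_l(F;f,w)$ in adapted coordinates, where $\delta(w)=a(w)$, and so it is nonnegative. The last assertion is Hilbert's theorem on invariants.
\end{proof}

Thus each $\cF(\beta)$ is the quotient of $\wt S$ for a semiample linearization. It is birational to $\gM$, because $R_{k,0}\subset R_{k,l}\subset I_k$.

\subsection{The critical values}\label{subsec:critical}
The $\cF(\beta)$ are also the quotients of $\Spec R$ by a two-dimensional torus. Variation of GIT~\cite{thaddeus} provides the critical values $\beta_i$, and morphisms from the model of a chamber to the models of its walls. By Proposition~\ref{prp:gitend} there is no critical value larger than $\frac n2-1$. On the model of a chamber every degree $(k,l)$ defines a $\QQ$-line bundle. It is ample if $l/k$ lies in the chamber, and it is the pull-back of an ample bundle if $l/k$ is one of the two walls. The element $1\in R_{0,1}$ cuts out an effective $\QQ$-Cartier divisor, which we denote by $\wh\Delta$ in the case of $\wh\cF$. The bundle of degree $(k,l)$ on $\wh\cF$ is then $k\lambda+l\wh\Delta$.

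For a degeneration $(K,f)$ we let
\[
\mu_f(\beta):=\min\{\ord F(f)/k\mid k>0,\ F\in R_{k,\beta k}\}.
\]
The minimum is attained for all sufficiently divisible $k$, independently of $f$. If $\beta$ lies in a closed chamber, it is attained exactly by those $F$ which generate the bundle of degree $(k,\beta k)$ at the center of the degeneration. Therefore $\mu_f$ is affine on each closed chamber.

\begin{proposition}\label{prp:mu}
We have $\mu_f(\beta)=\max_{w\in\Val(K)}\big(\nu_w(f)-\beta\,\delta(w)\big)$.
\end{proposition}
\begin{proof}
The inequality $\ge$ is the definition of $R$. Let $l=\beta k$ with $k$ sufficiently divisible, and let $c=1/(1+\beta)$. Evaluation at $f$ is a $K$-point of the dual of $\wt R_{k,l}$. It is semistable for $\SL(n)$, because $R_{k,l}\supset R_{k,0}\ne0$. By semistable reduction in GIT~\cite[Lemma 5.3]{mumford}, after a finite extension and a change of coordinates of determinant $1$, a primitive multiple of this point has semistable reduction. Thus there are $j>0$ and $F\in R_{jk,jl}$ such that
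\[
\ord F(f)=j\min_{G\in\wt R_{k,l}}\ord G(f)=j(k+l)\,m_c(f),
\]
the last equality by Proposition~\ref{prp:semiample}. If $w$ computes $m_c(f)$, then the right-hand side equals $jk(\nu_w(f)-\beta a(w))$, which is at most $jk(\nu_w(f)-\beta\delta(w))$.
\end{proof}

We call $w$ a \emph{maximizer} of $f$ if $\nu_w(f)=\mu_f(0)$.

\begin{corollary}\label{crl:firstchamber}
Let $\delta_f$ be the least value of $\delta$ on the maximizers of $f$. Then $\mu_f(\beta)=\mu_f(0)-\beta\delta_f$ for $0\le\beta\le\beta_1$. Along the degeneration, $\wh\Delta$ has order $\delta_f$, and $F\in I_k$, viewed as a rational section of $k\lambda+l\wh\Delta$, has order $\ord F(f)-k\mu_f(0)+l\delta_f$.
\end{corollary}
\begin{proof}
Let $w$ attain the maximum in Proposition~\ref{prp:mu} at an interior point of the first chamber. The affine function $\nu_w(f)-\beta\delta(w)$ is bounded above by the affine function $\mu_f$ and agrees with it at that point. So the two coincide on the chamber. Hence $w$ is a maximizer and $\delta(w)=\delta_f$. The remaining assertions follow from the description of local generators given above.
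\end{proof}

\section{The divisor $\Delta$}\label{sec:delta}

\subsection{Fano models}
A \emph{Fano model} of $P_K$ is a normal flat projective $O$-scheme $\cY$ with generic fiber $P_K$, such that $-K_\cY$ is $\QQ$-Cartier and ample and the special fiber $Y$ is klt. We allow finite extensions of $K$. The special fiber defines a valuation $w\in\Val(K)$. This valuation determines the anticanonical ring of $\cY$, and hence $\cY$ itself.

For $0\ne g\in V_K$ let $\cX_g\subset\cY$ be the closure of $X_g$. A multiple of $\Omega/g$ trivializes $K_{\cY/O}+\cX_g$. Therefore, for $u\in\Val(K)$,
\begin{equation}\label{logdisc}
\nu_w(g)-\nu_u(g)=\text{the log discrepancy of $u$ for the pair $(\cY,\cX_g+Y)$.}
\end{equation}
We say that $\cY$ is a \emph{Fano model of $f$} if $(\cY,\cX_f+Y)$ is log canonical, or equivalently if $w$ is a maximizer of $f$. In this case we write $X:=\cX_f|_Y$.

\begin{lemma}\label{lmm:models}
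Let $f',f''\in V_K$ define smooth hypersurfaces. There is a Fano model such that $(\cY,\frac12(\cX_{f'}+\cX_{f''})+Y)$ is log canonical. In particular every degeneration has a Fano model.
\end{lemma}
\begin{proof}
By the ACC for log canonical thresholds~\cite{hmx}, there is a rational $\epsilon_0\in(0,1)$ such that no threshold of an integral divisor on a klt variety of dimension $n-1$ lies in $(\frac{1-\epsilon_0}2,\frac12)$. The pair $(P_K,\frac{1-\epsilon_0}2(X_{f'}+X_{f''}))$ is K-semistable, since it interpolates between $P_K$ and a log canonical Calabi--Yau pair. By properness of K-moduli~\cite{lxz,xu}, after a finite extension it extends to a family over $O$ whose special fiber is a klt log Fano pair. As that fiber is integral, $\cX_{f'}\sim\cX_{f''}\sim-K_\cY$, and so $\cY$ is a Fano model. We conclude by the choice of $\epsilon_0$ and inversion of adjunction.
\end{proof}

\begin{lemma}\label{lmm:plt}
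Let $\cY$ be a Fano model of a degeneration $f$, with valuation $w$. The center of $f$ on $\cF^*$ lies in $\cF$ if and only if $(Y,X)$ is plt. In that case $\cY$ is the only Fano model of $f$, and $\delta_f=\delta(w)$.
\end{lemma}
\begin{proof}
If $(Y,X)$ is plt, then the ample divisor $X$ is irreducible and klt, with $K_X\sim0$. So $\cX_f$ defines a map $\Spec O\to\cF$.

Conversely, suppose that the center lies in $\cF$. After a finite extension $X_f$ has a model with trivial canonical class and klt special fiber. By inversion of adjunction, that fiber is the only valuation extending $\ord$ along which the logarithmic order of $\Res\,\Omega/f$ is minimal. On the normalization $\cX_f^\nu$ the pair $(\cX_f^\nu,\Diff(Y))$ is log canonical, and its log canonical class is trivialized by a multiple of the same form. Hence its special fiber is irreducible, and is its only lc center. By~\cite[Theorem 4.9]{kollar}, the only lc center of $(\cY,\cX_f+Y)$ properly contained in $\cX_f$ is $X$. The only lc center not contained in $\cX_f$ is $Y$, because $Y$ is klt. Thus $(Y,X)$ is plt.

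In the plt case the lc centers are $Y$, $\cX_f$ and $X$, and the pair has simple normal crossings at the generic point of $X$. So the maximizers of $f$ are the monomial valuations $w_\sigma$ at that point, where $\sigma:=w_\sigma(\cX_f)\ge0$ and $w_0=w$. For $\sigma>0$ the log Calabi--Yau pair induced on the divisor $w_\sigma$ has two lc places. Hence $w_\sigma$ is not the special fiber of a plt model, which proves uniqueness. The closure of a hyperplane of $P_K$ does not contain $X$, since its special fiber has smaller degree than $X$. By~\eqref{logdisc} we get $\nu_{w_\sigma}(y_1\cdots y_n)=\nu_w(y_1\cdots y_n)-\sigma$, so that $\delta(w_\sigma)=\delta(w)+\sigma$.
\end{proof}

\subsection{A family of pairs over $\cF$}\label{subsec:family}
Let $\cK$ be the closure of the locus of smooth hypersurfaces in the K-moduli stack of pairs $(Y,(1-\epsilon_0)X)$. It is of finite type, with affine diagonal~\cite{adl24,xu}. Let $\cP\subset\cK$ be the open substack where $(Y,X)$ is plt. The uniqueness argument in Lemma~\ref{lmm:plt} applies to any two plt families over a discrete valuation ring with the same generic fiber. Hence $\cP$ is separated, and so it is a Deligne--Mumford stack.

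By Chow's Lemma and resolution of singularities, there is a smooth variety $B$ with a proper, surjective and generically finite map to $\cP$. Let
\[
\pi\colon(\cY,\cX)\longrightarrow B
\]
be the induced family. We may assume that its generic fiber is $P_{\CC(B)}$, and we let $L$ be the closure of a hyperplane. Since the fibers are integral and $B$ is smooth, $K_\pi+\cX$ and $K_\pi+nL$ are linearly equivalent to pull-backs from $B$. Thus $\cX$ and $L$ are $\QQ$-Cartier. As $\cY$ is klt, the sheaves $\cO(jL)$ and $\cO(jL-\cX)$ are Cohen--Macaulay~\cite[Corollary 5.25]{km}. Therefore they are flat over $B$, and they restrict to the corresponding divisorial sheaves on the fibers. In particular $\cX\to B$ is flat, and it defines a map $B\to\cF$.

This map is proper. Indeed, a divisorial valuation of $\CC(B)$ with center on $\cF$ has a limit in $\cP$, by Lemmas~\ref{lmm:models} and~\ref{lmm:plt}, and hence it has a center on $B$.

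By Kawamata--Viehweg vanishing on the fibers, $\pi_*\cO(L)$ is locally free of rank $n$ and commutes with base change. Let $\Delta_B$ be the divisor of the rational map of line bundles
\[
\det\pi_*\cO(L)\dra\pi_*\cO(K_\pi+nL),\qquad x_1\wedge\dots\wedge x_n\longmapsto\Omega.
\]
The same map is defined for any Fano model over $O$. There, a basis of $\pi_*\cO(L)$ is a system of adapted coordinates, and $\Omega/x_1^n$ has order $a(w)=\delta(w)$ along $Y$. Thus the map vanishes to order $\delta(w)$. In particular $\Delta_B$ is effective. Moreover, if $\cY$ is a Fano model of $f$, then~\eqref{order} is the order at the closed point of $F$, viewed as a section of $k\lambda+l\Delta$. We can now state precisely the condition used in the introduction.

\begin{definition}\label{dfn:holo}
A section $F\in I_k$ of $k\lambda+l\Delta$ is \emph{holomorphic at the boundary} if $e_l(F;f,w)\ge0$ whenever $w$ is the valuation of a Fano model of a degeneration $f$.
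\end{definition}

\subsection{Varying the ambient Fano variety}
The next result allows us to descend $\Delta_B$ to $\cF$. The method is that of Bloch and Srinivas~\cite{bs}; compare Voisin's treatment of families of smooth Calabi--Yau hypersurfaces~\cite{voisin}.

\begin{proposition}\label{prp:rigid}
If $C$ is a complete curve in a fiber of $B\to\cF$, then $\Delta_B\cdot C=0$.
\end{proposition}
\begin{proof}
We may replace $C$ by any smooth finite cover. In this proof $(\cY,\cX)$ denotes the family over $C$. Since the moduli stack of polarized Calabi--Yau varieties is separated and Deligne--Mumford, we may assume that $\cX=X\times C$.

A plt pair $(Y,X)$ with $K_Y+X\sim0$ is log smooth at the codimension $1$ points of $X$, because the different is integral. Hence the locus where $(\cY,\cX)$ is not log smooth meets $\cX$ in dimension at most $n-3$, and this intersection does not dominate $X$. For general $x\in X$ the curve $\gamma:=\{x\}\times C$ therefore lies in the log smooth locus.

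\emph{Step 1: $\Delta_B\cdot C=-\cX\cdot\gamma$.} The sheaf $\cO(L)/\cO(L-\cX)$ is Cohen--Macaulay of rank $1$ on $\cX$, hence divisorial. Since $X$ has rational singularities and $H^1(\cO_X)=0$, it has the form $L_X\boxtimes\ell$ for a line bundle $\ell$ on $C$. Clearly $\deg\ell=L\cdot\gamma$. On the fibers $H^i(Y,(1-n)L)=0$ for $i\le1$, by duality and vanishing. So $\pi_*\cO(L)\cong\ell^{\oplus n}$, and
\[
\Delta_B\cdot C=(K_\pi+nL)\cdot\gamma-n\deg\ell=K_\pi\cdot\gamma=-\cX\cdot\gamma.
\]

\emph{Step 2: a cohomology class whose square computes $\cX\cdot\gamma$.} Let $\wt\cY\to\cY$ be a log resolution of $(\cY,\cX)$ which is an isomorphism over the log smooth locus. Let $\iota\colon\wt\cX\hookrightarrow\wt\cY$ be the strict transform of $\cX$, and let $\omega$ be the holomorphic $(n-2)$-form on $\wt\cX$ induced by a volume form $\omega_X$ of $X$. We set
\[
\alpha:=\iota_*[\omega]\in H^{n-1,1}(\wt\cY).
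\]
Note that $\dim\wt\cY=n$. The class of $\omega\wedge\bar\omega$ is Poincar\'e dual to $(\int_X\omega_X\wedge\bar\omega_X)\,\gamma$. By the self-intersection formula,
\begin{equation}\label{selfint}
\int_{\wt\cY}\alpha\wedge\bar\alpha=(\cX\cdot\gamma)\int_X\omega_X\wedge\bar\omega_X .
\end{equation}

\emph{Step 3: the left-hand side of~\eqref{selfint} vanishes.} Call a subvariety of $\wt\cY$ \emph{null} if $\alpha$ pulls back to zero on a resolution of it. The following are null.
\begin{enumerate}
\item[(a)] Subvarieties of dimension at most $n-2$, for reasons of type.
\item[(b)] Exceptional divisors $E$. Indeed $\alpha|_E$ is the Gysin image of the restriction of $\omega$ to $E\cap\wt\cX$, and no component of $E\cap\wt\cX$ dominates $X$.
\item[(c)] Strict transforms of fibers $Y$. On a resolution, $H^{n-1,1}$ is dual to $H^{n-2}(Y,\cO_Y)=0$.
\end{enumerate}
The integral of $p_1^*\alpha\wedge p_2^*\bar\alpha$ over an $n$-dimensional subvariety of $\wt\cY\times\wt\cY$ vanishes if one of its two projections is null. So it suffices to show that the diagonal is rationally equivalent to a combination of such subvarieties.

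The geometric generic fiber of $\cY\to C$ is a specialization of $P$. By specialization of cycles, its diagonal is rationally equivalent to a combination of products $Z\times Z'$ with $\dim Z+\dim Z'=n-1$. After a finite cover of $C$ this relation spreads to $\cY\times_C\cY$, up to cycles contained in fibers. One of $Z,Z'$ spreads to a subvariety of $\cY$ of dimension at most $\lfloor\frac{n-1}2\rfloor+1$, which is at most $n-2$ because $n\ge4$. We push the relation forward to $\cY\times\cY$. By the localization sequence it lifts to $\wt\cY\times\wt\cY$, up to cycles with one projection in the exceptional locus. Every cycle which occurs has a null projection, by (a), (b) or (c).
\end{proof}

\subsection{Descent to $\cF$}
\begin{proposition}\label{prp:descent}
The map $\wh\cF\to\cF^*$ is an isomorphism over $\cF$. The restriction $\Delta$ of $\wh\Delta$ to $\cF$ pulls back to $\Delta_B$, and its support is $\cF\setminus\cF^\circ$.
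\end{proposition}
\begin{proof}
Let $0<\beta<\beta_1$, and let $k$ be sufficiently divisible. Consider a divisorial valuation with center on $B$, and let $w$ be the valuation of the Fano model pulled back from $B$. By Corollary~\ref{crl:firstchamber} and Lemma~\ref{lmm:plt}, $\mu_f(\beta)=\nu_w(f)-\beta\delta(w)$. This says that the least order of an element of $R_{k,\beta k}$, viewed as a section of $k(\lambda+\beta\Delta_B)$, is zero. As this holds for all such valuations, these sections are regular and have no common zero on $B$.

They define a morphism from $B$ to $\wh\cF$, under which $\wh\Delta$ pulls back to $\Delta_B$. It is proper and surjective onto the preimage of $\cF$. A curve in a fiber of $\wh\cF$ over $\cF$ would be dominated by a complete curve in a fiber of $B\to\cF$. By Proposition~\ref{prp:rigid} the ample class $\lambda+\beta\wh\Delta$ would have degree zero on it, which is absurd. The first assertion now follows from Zariski's Main Theorem.

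Let $f$ be a degeneration centered at a given point of $\cF$. The point lies outside $\Delta$ if and only if $\delta(w)=0$. By Lemma~\ref{lmm:adapted} this means that the Fano model of $f$ is isomorphic to $P_O$. By Lemma~\ref{lmm:plt} this happens exactly when the point lies in $\cF^\circ$.
\end{proof}

\section{The birational modifications}\label{sec:flips}

\subsection{Generic members of a lattice}
Definition~\ref{dfn:ring} imposes a condition for every pair $(f,w)$. We will show that the conditions coming from Fano models imply all the others.

For $w\in\Val(K)$ let $\Lambda_w:=\{g\in V_K\mid\nu_w(g)\ge0\}$. This is an $O$-lattice, because a primitive form $g$ has log canonical threshold at least $1/n$, so that $w(g)\le n\,a(w)$. For any lattice $\Lambda\subset V_K$ we let $\nu_u(\Lambda):=\min_{g\in\Lambda}\nu_u(g)$, and we let $\Sigma(\Lambda)$ be the set of $u\in\Val(K)$ at which this number takes its maximal value $m(\Lambda)$.

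Let $\cZ\to P_O$ be a log resolution of the special fiber and of the base ideal of $\Lambda$, which is an isomorphism over $K$. Then $m(\Lambda)-\nu_u(\Lambda)$ is the log discrepancy of $u$ for a sub-pair $(\cZ,\Xi)$, where $\Xi$ is supported on the special fiber and has coefficients at most $1$. So $\Sigma(\Lambda)$ consists of the monomial valuations along the strata of $\Xi^{=1}$. After a finite extension these strata are geometrically irreducible, and we identify each of these valuations with its extensions.

Since $\nu_w(\Lambda_w)=0$, we have $m(\Lambda_w)\ge0$. It follows that
\begin{equation}\label{dominate}
\nu_u\ge\nu_w\ \text{on $V_K$},\qquad\delta(u)\le\delta(w),\qquad\text{for all } u\in\Sigma(\Lambda_w).
\end{equation}

\begin{lemma}\label{lmm:generic}
Let $g_1,\dots,g_N$ be a basis of $\Lambda_w$. Over the Gauss extension $K(z_i',z_i'')$, let $f':=\sum z'_ig_i$ and $f'':=\sum z_i''g_i$. Let $\cY$ be a model as in Lemma~\ref{lmm:models}, with valuation $u$.
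\begin{enumerate}
\item The lc places of $(\cY,\frac12(\cX_{f'}+\cX_{f''})+Y)$ are the elements of $\Sigma(\Lambda_w)$. They are maximizers of both $f'$ and $f''$. In particular $\cY$ is a Fano model of the degeneration $f'$.
\item If $f\in V_K$ and $F\in I_k$, then $e_l(F;f,w)\ge e_l(F;f',u)$.
\item If $\Sigma(\Lambda_w)$ has only one element, then the center of $f'$ lies in $\cF$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m:=m(\Lambda_w)$. The closures $\cD',\cD''\subset\cZ$ of $X_{f'},X_{f''}$ are generic members of a free linear system, so $\Xi+\cD'+\cD''$ has simple normal crossing support. The function $m-\nu(f')$ is the log discrepancy for $(\cZ,\Xi+\cD')$, and similarly for $f''$. Hence $\nu(f')$ and $\nu(f'')$ have maximum $m$, and their average equals $m$ exactly on $\Sigma(\Lambda_w)$. Item~(1) follows by~\eqref{logdisc}.

For Item~(2), scale $f$ so that $\nu_w(f)=0$. Then $f\in\Lambda_w$, so $F(f)$ is a value of the polynomial $F(f')$ at an integral point, and $\ord F(f)\ge\ord F(f')$. Moreover $\nu_u(f')=m\ge0$, and $\delta(u)\le\delta(w)$ by~\eqref{dominate}.

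In the situation of Item~(3), the pair $(Y,\frac12(X'+X''))$ induced on the special fiber is klt. The valuation $u$ is defined over a finite extension of $K$, hence so is $\cY$. Thus $X'$ and $X''$ are generic members of one linear system on $Y$. By Bertini's Theorem on a log resolution of this system, $(Y,X')$ is plt. We conclude by Lemma~\ref{lmm:plt}.
\end{proof}

\subsection{The ring $R$ as a ring of sections}
\begin{proposition}\label{prp:sections}
For $F\in I_k$ the following are equivalent:
\begin{enumerate}
\item $F\in R_{k,l}$.
\item $F$ is a regular section of $k\lambda+l\wh\Delta$ on $\wh\cF$.
\item $F$ is holomorphic at the boundary, as a section of $k\lambda+l\Delta$.
\end{enumerate}
In particular $R_{k,l}=H^0(\wh\cF,k\lambda+l\wh\Delta)$.
\end{proposition}
\begin{proof}
By Corollary~\ref{crl:firstchamber}, Item~(2) says that $e_l(F;f,w)\ge0$ whenever $w$ is a maximizer of $f$. So (1) implies (2), and (2) implies (3). Lemma~\ref{lmm:generic} shows that (3) implies (1). Since $\wh\Delta$ is disjoint from $\cF^\circ$, every section of $k\lambda+l\wh\Delta$ comes from $I_k$, by~\eqref{invariants}.
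\end{proof}

\begin{corollary}\label{crl:contraction}
If $0<\beta<\beta'$, then $\cF(\beta)\dra\cF(\beta')$ extracts no divisor. Every $\cF(\beta)$ contains $\cF^\circ$ as an open subset.
\end{corollary}
\begin{proof}
By Proposition~\ref{prp:sections}, $\cF(\beta)$ is the ample model of the big divisor $\lambda+\beta\wh\Delta$ on the fixed variety $\wh\cF$. The map to the ample model extracts no divisor. It contracts exactly the prime divisors contained in the augmented base locus, and it is an open embedding outside this locus (cf.~\cite{bcl}). Since $\lambda+\epsilon\wh\Delta$ is ample, the augmented base locus increases with $\beta$ and is contained in the support of $\wh\Delta$.
\end{proof}

\subsection{The centers}
\begin{proposition}\label{prp:centers}
Let $f$ be a degeneration with center $x\in\cF$, and let $(Y,X)$ be the geometric special fiber of its Fano model. Then $x$ lies outside the stable base locus of $\lambda+\beta\wh\Delta$ if and only if~\eqref{lcpair} is log canonical for all linearly independent $H_1,\dots,H_n\in|L|$.
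\end{proposition}
\begin{proof}
Let $w$ be the valuation of the model. The order of $F\in R_{k,l}$ along the degeneration is $e_l(F;f,w)$. So $x$ lies outside the stable base locus if and only if $\mu_f(\beta)=\nu_w(f)-\beta\delta(w)$. By Proposition~\ref{prp:mu} this means that
\begin{equation}\label{semistable}
\nu_w(f)-\nu_u(f)+\beta\big(\delta(u)-\delta(w)\big)\ge0\qquad\text{for all }u\in\Val(K).
\end{equation}
Let $y_1,\dots,y_n$ be coordinates adapted to $w$, and let $\cH_i\subset\cY$ be the closures of the coordinate hyperplanes. Their restrictions to $Y$ are linearly independent, and every basis of $H^0(Y,L)$ arises in this way after a finite extension. By~\eqref{logdisc}, the log discrepancy of $u$ for the pair
\[
\Big(\cY,\ \tfrac1{1+\beta}\cX_f+\tfrac\beta{1+\beta}(\cH_1+\dots+\cH_n)+Y\Big),
\]
multiplied by $1+\beta$, is at least the left-hand side of~\eqref{semistable}. Equality holds if suitable multiples of the $y_i$ are adapted to $u$. Such a basis exists for every $u$, by the theorem of elementary divisors. Hence~\eqref{semistable} holds if and only if all these pairs are log canonical. We conclude by adjunction and its inversion.
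\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two descriptions of $R$ agree by Proposition~\ref{prp:sections}. Item~(1) is part of Proposition~\ref{prp:descent}. Item~(2) is Theorem~\ref{thm:fg} together with Subsection~\ref{subsec:critical}. Item~(3) follows from~\eqref{bbend} and Propositions~\ref{prp:gitend} and~\ref{prp:descent}. In Item~(4), $\Delta$ denotes the divisor cut out by $1\in R_{0,1}$. The morphisms and the assertions on ampleness come from Subsection~\ref{subsec:critical}, and the rest from Corollary~\ref{crl:contraction}. For Item~(5), choose a point of $B$ over the given point, and apply Proposition~\ref{prp:centers} to a divisorial valuation centered there. The condition on~\eqref{lcpair} is unaffected by extension of the algebraically closed ground field.
\end{proof}

\begin{example}[The hyperelliptic tower]
Let $q=x_1^2+\dots+x_\rho^2$ with $3\le\rho\le n$. Following Mori~\cite{mori}, let $\cY:=V(q-ty)\subset\PP(1^n,2)_O$, and cut it with the generic form of weighted degree $n$. The generic fiber of $\cY$ is $P_K$, and $Y=V(q)$. The pair $(Y,X)$ is plt. This follows from Bertini's Theorem, except at the vertex when $n$ is odd. There the double cover of $X$ is a hypersurface singularity with quadratic part of rank at least $3$, so it is canonical. Since $Y\not\cong P$, we get points of $\Delta$. In particular $\Delta\ne0$ for every $n$.

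Suppose that $\rho<n$ or that $n$ is even. Then $X$ does not contain the locus $x_1=\dots=x_\rho=0$. Its blow-up has log discrepancy $\rho-2$, and the coordinate hyperplanes have total multiplicity $\rho$ along it (on the double cover, if $\rho=n$). So the point lies in the stable base locus for $\beta>\frac\rho2-1$. For $n=4$ we find the values $1$ and $\frac12$, which are the critical values attached in~\cite{lo18} to double covers of a smooth quadric and of a quadric cone.
\end{example}

\section{The Koecher principle and Looijenga's $\QQ$-factorialization}\label{sec:koecher}
We will show that for $n\le5$ the conditions defining $R$ follow from those imposed by degenerations centered in $\cF$. In view of Lemma~\ref{lmm:generic}, the task is to enlarge a given lattice $\Lambda_w$ until $\Sigma$ becomes a single valuation.

\subsection{Maximal lattices}
\begin{lemma}\label{lmm:maximal}
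For every $w\in\Val(K)$ there is $u\in\Sigma(\Lambda_w)$ with the following property: if $u'\in\Sigma(\Lambda_u)$, then $\nu_{u'}=\nu_u$ on $V_{K'}$ for every extension $K'$.
\end{lemma}
\begin{proof}
After a finite extension we may assume that the resolution $\cZ$ attached to $\Lambda_w$ is semistable, with geometrically irreducible strata. Then $\Sigma(\Lambda_w)$ is the set of rational points of a subcomplex of the dual complex of the special fiber. For these valuations $\nu_u$ commutes with extension of $K$.

Fix a basis $g_1,\dots,g_N$ of $V_K$. For $u\in\Sigma(\Lambda_w)$ let $v(u):=\sum\nu_u(g_i')$, where $g_1',\dots,g_N'$ is a basis of determinant $1$ with respect to the $g_i$ which diagonalizes $\nu_u$. Equivalently, $v(u)$ is the value on $\det(g_i(p_j))\in V_K^{\otimes N}$ of the function $\nu$ attached to the product valuation $u\otimes\dots\otimes u$ on $P_K^N$. As $u$ moves in a simplex, this product is a monomial valuation at a fixed stratum of the $N$-fold fiber power of $\cZ$, which is toroidal. The value of a fixed form under a monomial valuation is a rational piecewise affine function of the weights. Therefore $v$ attains its maximum at a rational point $u$.

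Let $u'\in\Sigma(\Lambda_u)$. By~\eqref{dominate} we have $\nu_{u'}\ge\nu_u$. Hence $u'\in\Sigma(\Lambda_w)$ and $v(u')\ge v(u)$. By maximality $v(u')=v(u)$, which forces $\nu_{u'}=\nu_u$.
\end{proof}

\subsection{A bound for anticanonical systems}
The next lemma is a consequence of results of Alexeev~\cite{alexeev} and Prokhorov~\cite{prokhorov}.

\begin{lemma}\label{lmm:bound}
Let $Z$ be a normal projective variety over an algebraically closed field of characteristic zero. Suppose that $(Z,\frac12(D'+D''))$ is klt for some $D',D''\in|-K_Z|$. Then $h^0(-K_Z)\le10$ if $\dim Z\le2$, and $h^0(-K_Z)\le50$ if $\dim Z=3$.
\end{lemma}
\begin{proof}
We may assume that $Z$ is $\QQ$-factorial. The log discrepancies of $(Z,|-K_Z|)$ are positive integers, so the linear system is mobile and the pair is canonical. After a crepant modification, which does not decrease $h^0(-K_Z)$, the pair is terminal. If $\dim Z\le2$, then $Z$ is smooth and the system is free. If $\dim Z=3$, then the system has at most isolated base points, at smooth points of $Z$~\cite[Lemma 1.22]{alexeev}. In all cases $-K_Z$ is Cartier and nef.

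Suppose that $-K_Z$ is big. For $\dim Z\le2$ the bound is classical. For $\dim Z=3$ the anticanonical model is a Fano threefold with canonical Gorenstein singularities. Hence $(-K_Z)^3\le72$ by~\cite{prokhorov}, and $h^0(-K_Z)=\frac12(-K_Z)^3+3\le39$.

If $-K_Z$ is not big, then the system is free. Let $\phi\colon Z\to T$ be the induced map with connected fibers, and write $-K_Z=\phi^*H$. A general member of $|-K_Z|$ has at most two connected components~\cite[Proposition 4.37]{kollar}. So if $\dim T\le1$, then $h^0(-K_Z)\le3$.

There remains the case of a genus one fibration over a surface. The canonical bundle formula of Kodaira and Fujita~\cite{fujita} gives a klt pair $(T,\Theta)$ with $K_T+\Theta+H\sim_\QQ0$, whose nonzero coefficients are at least $\frac1{12}$. In particular $H^1(\cO_T)=0$. If $\Theta=0$, a general member of $|H|$ has genus $1$, so $K_T+H$ is effective and hence trivial. Then $T$ is a Gorenstein del Pezzo surface, and $h^0(H)\le10$.

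If $\Theta\ne0$, a general member of $|H|$ is rational, $\Theta\cdot H=2$ and $h^0(H)=H^2+2$. Thus $T$ is a surface of minimal degree. So $H^2\le4$, or else $T$ is a rational normal scroll, possibly a cone. In the latter case we pass to the minimal resolution. The crepant pull-back of $\Theta$ is effective, has coefficients less than $1$, and has degree $1$ on the rulings. So it has a horizontal component $\Gamma$ different from a chosen section of minimal self-intersection. Such a curve satisfies $\Gamma\cdot H\ge\frac12H^2$. Its coefficient is at least $\frac1{12}$, so $\Gamma\cdot H\le24$. Hence $H^2\le48$.
\end{proof}

\subsection{Quartics and quintics}
\begin{proposition}\label{prp:unique}
Let $n\le5$, and let $u$ be as in Lemma~\ref{lmm:maximal}. Then $\Sigma(\Lambda_u)$ has only one element.
\end{proposition}
\begin{proof}
Suppose not. Apply Lemma~\ref{lmm:generic} to $u$, and let $\cY'$ be a $\QQ$-factorial dlt modification of $(\cY,\frac12(\cX_{f'}+\cX_{f''})+Y)$. Let $Y'$ be its reduced special fiber, and let $\cX',\cX''$ be the strict transforms of the two hypersurfaces. Then $Y'$ is connected and reducible. Let $Z$ be a minimal stratum of $Y'$, so that $\dim Z\le n-2$. After enlarging the residue field, $Z$ is geometrically irreducible. Since the pair is dlt, $Z$ is normal and is not contained in $\cX'\cup\cX''$.

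The components of $Y'$ belong to $\Sigma(\Lambda_u)$, and $m(\Lambda_u)=0$. Hence $\Omega/f'$ trivializes $K_{\cY'}+Y'+\cX'$, and similarly for $f''$. Taking iterated residues, we get effective integral divisors $D',D''\in|-K_Z|$, with $D'\ge\cX'|_Z$. By adjunction and minimality of $Z$, the pair $(Z,\frac12(D'+D''))$ is klt.

Let $g\in\Lambda_u\setminus t\Lambda_u$, over the current base field. By Lemma~\ref{lmm:maximal}, the rational function $g/f'$ has value $0$ under every valuation in $\Sigma(\Lambda_u)$. So its only poles are along $\cX'$. Since $\Sigma(\Lambda_u)$ contains the monomial valuations centered at the generic point of $Z$, its restriction to $Z$ is not zero. Thus $\Lambda_u/t\Lambda_u$ embeds in $H^0(Z,D')$, and $h^0(-K_Z)\ge N$. But $N=35$ for $n=4$, and $N=126$ for $n=5$. This contradicts Lemma~\ref{lmm:bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quintic}]
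A regular section of $k\lambda+l\Delta$ on $\cF$ is given by some $F\in I_k$. Let $f$ be a degeneration and $w\in\Val(K)$. Choose $u$ as in Lemma~\ref{lmm:maximal}, so that $\Sigma(\Lambda_u)=\{u\}$ by Proposition~\ref{prp:unique}. Let $f'$ be the generic member of $\Lambda_u$. By~\eqref{dominate} and Lemma~\ref{lmm:generic},
\[
e_l(F;f,w)\ge e_l(F;f,u)\ge e_l(F;f',u).
\]
By Item~(3) of that lemma the center of $f'$ lies in $\cF$. By Corollary~\ref{crl:firstchamber} and Lemma~\ref{lmm:plt}, the last number is the order of our section along $f'$, so it is nonnegative. Thus $F\in R_{k,l}$.

Suppose that $\wh\cF\setminus\cF$ contained a prime divisor. Then a large multiple of the ample class $\lambda+\epsilon\wh\Delta$ would have a rational section with a pole along that divisor and nowhere else. This contradicts what we have just proved, by Proposition~\ref{prp:sections}. Hence $\wh\cF\to\cF^*$ is small, and the relatively ample divisor $\wh\Delta$ is the closure of $\Delta$.
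\end{proof}

\begin{remark}
The hypothesis $n\le5$ is used only in the last three sentences of the proof of Proposition~\ref{prp:unique}. Theorem~\ref{thm:quintic} holds for every $n$ for which that proposition does.
\end{remark}

\end{document}
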